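# Convergence to equilibrium of self-gravitating viscous gases, based on balanced charts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every global weak solution of the three-dimensional Navier–Stokes–Fourier–Poisson system, in a bounded insulated container, converges to a single static equilibrium at an algebraic rate. The equation of state is assumed to be analytic. The data may be large and may contain vacuum, and the equilibria may be unstable or form a continuum. In the absence of self-attraction, analyticity is not needed and the convergence is exponential, uniformly over all solutions with given mass, energy and lower bound on the entropy. No pointwise bounds on the density or temperature are assumed. The proof uses two charts that are "balanced" in the sense of Newton. The first controls the temperature and its logarithm together. The second yields a finite-dimensional manifold of positive states, whose entropy is compared with that of the solution.

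## 1. Introduction

This paper determines the long-time behaviour of a viscous, heat-conducting gas moving under its own gravity in a closed container. Thermodynamics predicts that such a gas settles into an equilibrium. We prove this for all weak solutions, and obtain a rate.

Suppose that the gas occupies a bounded domain $\Omega\subset\mathbb R^3$, and has density $\rho$, velocity $u$ and temperature $\vartheta$. These satisfy

$$
\begin{gathered}
\partial_t\rho+\operatorname{div}(\rho u)=0,\\
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=\operatorname{div}\mathbb S+\rho\nabla\Phi,\\
\partial_t\eta+\operatorname{div}(\eta u)-\operatorname{div}\frac{k\nabla\vartheta}{\vartheta}\ \ge\ \frac{\mathbb S:\nabla u}{\vartheta}+\frac{k|\nabla\vartheta|^2}{\vartheta^2},
\end{gathered}\tag{1.1}
$$

where $p$ is the pressure, $\eta$ the entropy per unit volume, $\mathbb S$ the viscous stress and $k$ the conductivity. The velocity and the normal heat flux vanish on $\partial\Omega$, and the total energy is constant. The potential is

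$$
\Phi=F+K\rho,\qquad (K\rho)(x):=G\int_\Omega\frac{\rho(x')}{|x-x'|}\,dx', \tag{1.2}
$$

where $F$ is a given external potential. Self-gravitation is the case $G>0$, and the ordinary Navier–Stokes–Fourier system is the case $G=0$.

The total entropy increases, but there are two obstacles to deducing convergence from this. First, when $G>0$ there can be a continuum of equilibria with the same mass, energy and entropy (Example 6.2). Compactness arguments cannot then exclude an endless drift along the continuum. Second, the usual remedy for drift, the Łojasiewicz–Simon inequality, applies in a function space on which the entropy is analytic. Weak solutions are not known to enter such a space, since $\rho$ may vanish and $\rho$, $\vartheta$ and $1/\vartheta$ may be unbounded at all times.

Our main result, Theorem 6.1, is that each weak solution nevertheless has an equilibrium $(r_*,\Theta_*)$ for which

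$$
\|\rho(t)-r_*\|_{L^{5/3}}+\|\vartheta(t)-\Theta_*\|_{L^4}+\|\sqrt\rho\,u(t)\|_{L^2}\le C(1+t)^{-\gamma},\qquad \gamma>0. \tag{1.3}
$$

If $G\le0$, the right-hand side can be replaced by $Ce^{-\gamma t}$.

The idea we borrow comes from information geometry. Newton [15] represents a positive function $v$ by the sum $v-1+\log v$. Both $v$ and $\log v$ are Lipschitz functions of this *balanced* coordinate, so one norm controls the two. He centres the chart to impose a mass constraint, and obtains finite-dimensional families as preimages of linear subspaces. Applied to the temperature, this chart gives one number at each time that approximates $\vartheta$ on both the linear and the logarithmic scale. Applied to the density, an analogous chart gives a finite-dimensional analytic family of positive states. Łojasiewicz's inequality is used only on that family.

Section 2 describes the model and earlier work. Section 3 introduces the balanced temperature and the basic estimates. Section 4 shows that a solution comes close to an equilibrium along a sequence of times. Section 5 constructs the finite-dimensional manifold, and Section 6 proves the main result and gives two examples.

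## 2. The Navier–Stokes–Fourier–Poisson system

Let $\Omega$ be bounded, connected and Lipschitz, let $F\in W^{1,\infty}(\Omega)$, and let $G\in\mathbb R$. We write $\|\cdot\|_q$ for the $L^q(\Omega)$ norm, $(\cdot,\cdot)$ for the $L^2$ pairing and $\langle\cdot\rangle$ for the mean over $\Omega$. Integrals without limits are over $\Omega$, and $A\asymp B$ means $cB\le A\le CB$.

The operator $K$ is symmetric, and $(Kw,w)$ has the sign of $G$. It is bounded from $L^q$ to $W^{2,q}$ for $1<q<\infty$. In particular, it maps $L^{5/3}$ boundedly into $W^{1,15/4}$, and compactly into $L^\infty\cap W^{1,3}$.

We use the standard constitutive relations of [8] for a monatomic gas with radiation. With $Z=\rho\vartheta^{-3/2}$ and $a>0$, the pressure and the energy and entropy per unit volume are

$$
p=\vartheta^{5/2}P(Z)+\tfrac a3\vartheta^4,\qquad e=\tfrac32\vartheta^{5/2}P(Z)+a\vartheta^4,\qquad \eta=\rho Q(Z)+\tfrac{4a}3\vartheta^3,
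$$

where $Q'(Z)=-\tfrac32Z^{-2}\big(\tfrac53P(Z)-ZP'(Z)\big)$. The stress is

$$
\mathbb S=\mu(\vartheta)\big(\nabla u+\nabla u^T-\tfrac23\operatorname{div}u\,\mathbb I\big)+\mu_b(\vartheta)\operatorname{div}u\,\mathbb I .
$$

The hypotheses are as follows.

- **(C1)** $P\in C^1[0,\infty)\cap C^2(0,\infty)$, $P(0)=0$ and $P'>0$ on $[0,\infty)$. The ratio $P(Z)/Z^{5/3}$ has a finite positive limit at infinity, and $0<\frac53P-ZP'\le CZ$ for $Z>0$.
- **(C2)** $\mu$, $\mu_b$ and $k$ are continuous, $\mu\asymp1+\vartheta$, $0\le\mu_b\le C(1+\vartheta)$, and $k\ge c(1+\vartheta^2)$.
- **(C3)** If $G>0$, then $P$ is real-analytic on $(0,\infty)$.

Let $f:=e-\vartheta\eta$ be the free energy, and $g:=f_\rho$ the chemical potential. Direct calculation gives

$$
p_\rho=\rho g_\rho,\qquad g_\vartheta=-\eta_\rho,\qquad e_\vartheta=\vartheta\eta_\vartheta . \tag{2.1}
$$

By (C1), $P'\asymp1+Z^{2/3}$, $Q$ is decreasing, and $|Q(Z)|\le C(1+|\log Z|)$. Moreover,

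$$
\begin{gathered}
p\asymp e\asymp\rho\vartheta+\rho^{5/3}+\vartheta^4,\qquad p_\rho\asymp\vartheta+\rho^{2/3},\\
4a\vartheta^3\le e_\vartheta\le C(\rho+\vartheta^3),\qquad 0<p_\vartheta\le C(\rho+\vartheta^3).
\end{gathered}\tag{2.2}
$$

The static energy and the total entropy are

$$
E(\rho,\vartheta):=\int\big(e(\rho,\vartheta)-\tfrac12\rho K\rho-\rho F\big),\qquad S(t):=\int\eta(\rho(t),\vartheta(t)).
$$

A *weak solution* is a triple on $(0,\infty)\times\Omega$ with the following properties.

- **(W1)** $\rho\ge0$, $\rho\in C([0,\infty);L^1)$, $\int\rho=M>0$, and $\vartheta>0$ almost everywhere. Locally in time, $\rho^{5/3}+\vartheta^4+\rho|u|^2\in L^\infty(L^1)$, $u\in L^2(H^1_0)$ and $\vartheta,\log\vartheta\in L^2(H^1)$.
- **(W2)** If $b(\lambda)=\lambda$, or if $b\in C^1[0,\infty)$ with $b$ and $\lambda b'(\lambda)$ bounded, then
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0,$$
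with test functions that need not vanish on $\partial\Omega$.
- **(W3)** The second equation in (1.1) holds in the sense of distributions.
- **(W4)** $\frac12\int\rho|u|^2+E(\rho,\vartheta)$ equals a constant $E_0$ for almost all $t$.
- **(W5)** For almost all $t_1<t_2$, the difference $S(t_2)-S(t_1)$ is at least the integral of the last right-hand side in (1.1) over $(t_1,t_2)\times\Omega$.

In smooth domains, with $C^1$ transport coefficients and $k\asymp1+\vartheta^3$, such solutions exist globally for large data. See [8, 11] for $G=0$, and Ducomet and Feireisl [2], with zero magnetic field, for $G>0$. We use only (W1)–(W5), and not the way in which a solution was constructed.

Let $Q(\infty)\in[-\infty,\infty)$ be the limit of $Q$. For $S_0>MQ(\infty)$, let $\mathcal C=\mathcal C(M,E_0,S_0)$ be the class of weak solutions with mass $M$, energy $E_0$ and $S\ge S_0$ almost everywhere. This class is invariant under forward time shifts. Since $S>MQ(\infty)$ and $S$ increases, every weak solution belongs to such a class after an arbitrarily small shift.

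An *equilibrium* is a pair $(r,\Theta)$, with $r\in W^{1,\infty}(\Omega)$, $\inf r>0$ and $\Theta>0$ constant, for which $g(r,\Theta)-Kr-F$ is constant. By (2.1), $(r,0,\Theta)$ is then a stationary weak solution.

The long-time theory for large data has relied largely on uniqueness of the equilibrium. Feireisl and Petzeltová treated barotropic flows in [9]. For the full system with $G=0$, they proved convergence without a rate in [10]; see also [11]. Villani [19] and Zhang and Zi [20] obtained rates for the full system on the torus, assuming uniform-in-time bounds on the solution that are unavailable for weak solutions. For barotropic flows without forces, Fang, Zi and Zhang [5] proved exponential decay when the density is bounded, and Peng, Shi and Wu [16] removed that assumption.

With self-gravitation, equilibria need not be unique [1]. Barotropic weak solutions are studied in [3], and stabilisation under spherical symmetry in [4]. We know of no earlier theorem giving convergence to a single equilibrium for general three-dimensional data when $G>0$, or an unconditional rate for weak solutions of the full system when $G=0$.

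Several of our tools are established ones. The density-dependent multiplier of Lemma 3.2 belongs to the Lions–Feireisl theory, and multipliers of this kind are used for decay estimates in [5, 16]. The relative energy of Section 5 is a modification of that in [7]. Reduction to Łojasiewicz's inequality [14] is due to Simon [18]. Times of large dissipation are treated separately, as in the work of Grasselli and Poiatti [13] on the Cahn–Hilliard equation. The new step is Proposition 6.1, which bounds the entropy deficit relative to the finite-dimensional manifold by the entropy produced in a fixed time.

## 3. The balanced temperature

Fix a class $\mathcal C$. The constants $c,C>0$ may depend on $\Omega$, $F$, $G$, the constitutive functions and $(M,E_0,S_0)$, but not on the solution.

By (W1) and (W3), $\rho u$ has a version that is weakly continuous in $L^{5/4}$. For each solution we fix a set $\mathcal T$ of times, of full measure and invariant under $t\mapsto t+1$, with the following properties. On $\mathcal T$, $\rho u$ equals this version, the functions $u$, $\vartheta$ and $\log\vartheta$ belong to the spaces in (W1), $S\ge S_0$, and (W4) and (W5) hold. Statements about individual times refer to $\mathcal T$.

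Let $\chi(v):=v-1+\log v$ be Newton's chart, a bijection from $(0,\infty)$ onto $\mathbb R$. Its two variable terms increase together, and so

$$
|v-v'|+|\log v-\log v'|=|\chi(v)-\chi(v')|. \tag{3.1}
$$

We define the *balanced temperature* and the *dissipation* by

$$
T(t):=\chi^{-1}\big(\langle\chi(\vartheta(t))\rangle\big),\qquad D(t):=\|\nabla u(t)\|_2^2+\|\nabla\chi(\vartheta(t))\|_2^2 .
$$

The Sobolev–Poincaré inequality and (3.1) give

$$
\|u\|_6+\|\vartheta-T\|_6+\|\log\vartheta-\log T\|_6\le CD^{1/2}. \tag{3.2}
$$

Bounds on $\nabla\vartheta$ and $\nabla\log\vartheta$ are standard [8]. The purpose of the chart is to provide the same centre, $T$, for both.

**Lemma 3.1.** *For any solution in $\mathcal C$:*

(i) $\|\rho\|_{5/3}+\|\vartheta\|_4+\|\sqrt\rho\,u\|_2+|S|+T\le C$, *and* $\|\sqrt\rho\,u\|_2^2\le CD$.

(ii) $S(t_2)-S(t_1)\ge c\int_{t_1}^{t_2}D\,dt$ *for* $t_1<t_2$.

(iii) *There is a $\delta_0\in(0,1]$ such that, whenever $D\le\delta_0$, we have $T\ge c$ and*

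$$
\|h(\rho,\vartheta)-h(\rho,T)\|_1\le CD^{1/2}\qquad\text{for } h=p,\ e,\ \eta .
$$

*Proof.* We have $|(K\rho,\rho)|\le M\|K\rho\|_\infty\le C\|\rho\|_{5/3}$. So (W4) and (2.2) bound the first three terms in (i). Since $\chi(\vartheta)\le2\vartheta$, $T$ is bounded. Also $\int\rho|u|^2\le\|\rho\|_{3/2}\|u\|_6^2\le CD$.

Choose $\sigma$ with $Q(\infty)<\sigma<S_0/M$. The function $Z(Q(Z)-\sigma)$ is bounded above, and so $\eta-\sigma\rho\le C(\vartheta^{3/2}+\vartheta^3)$. Therefore

$$
0<S_0-\sigma M\le S-\sigma M\le C\int(\vartheta^{3/2}+\vartheta^3).
$$

This bounds $S$, completing (i), and shows that $\|\vartheta\|_3\ge c$.

By (C2), $\mu/\vartheta\ge c$ and $k/\vartheta^2\ge c\,\chi'(\vartheta)^2$. For $u\in H^1_0$, integration by parts gives $\|\nabla u+\nabla u^T-\frac23\operatorname{div}u\,\mathbb I\|_2^2\ge2\|\nabla u\|_2^2$. Thus (ii) follows from (W5).

The lower bound on $\|\vartheta\|_3$ and (3.2) give $T\ge c$ for small $D$. By (2.1) and (2.2), the differences in (iii) are bounded pointwise by

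$$
C(\rho+\vartheta^3+T^3)|\vartheta-T|\quad\text{for } p,\ e,\qquad C\rho|\log\vartheta-\log T|+C|\vartheta^3-T^3|\quad\text{for }\eta .
$$

Hölder's inequality, (i) and (3.2) now give (iii). ∎

The dissipation contains no derivative of the density, so we obtain information on $\rho$ from the momentum equation. We use the Bogovskii operator $\mathcal B$; see [12] and the appendix of [8]. It is linear, acts on functions of mean zero, and satisfies $\operatorname{div}\mathcal Bz=z$. It preserves $C_c^\infty(\Omega)$. It is bounded from $L^q$ to $W_0^{1,q}$ for $1<q<\infty$, and from $(W^{1,6/5}(\Omega))^*$ to $L^6$.

For a bounded $b$ as in (W2), and for $\zeta\in L^\infty(\Omega)$ and $\omega\in W^{1,\infty}(\Omega)$, let

$$
\begin{gathered}
z:=b(\rho)-\zeta-\langle b(\rho)-\zeta\rangle,\qquad X:=\omega\mathcal Bz,\\
I:=\int\rho u\cdot X,\qquad V:=\int\big(p(\rho,\vartheta)\operatorname{div}X+\rho\nabla\Phi\cdot X\big).
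\end{gathered}\tag{3.3}
$$

**Lemma 3.2.** *With constants depending also on $b$, $\|\zeta\|_\infty$ and $\|\omega\|_{W^{1,\infty}}$, we have $|V|\le C$, $|I|\le C\|\sqrt\rho\,u\|_2\|z\|_2$, and*

$$
\Big|I(t_2)-I(t_1)-\int_{t_1}^{t_2}V\,dt\Big|\le C\int_{t_1}^{t_2}\big(D+D^{1/2}\|z\|_2\big)\,dt . \tag{3.4}
$$

*Proof.* The function $z$ is bounded, and is continuous in time with values in every $L^q$, $q<\infty$. Since $W^{1,6/5}\subset L^2$, (W2) gives

$$
\|\partial_tb(\rho)\|_{(W^{1,6/5})^*}\le CD^{1/2}. \tag{3.5}
$$

Hence

$$
\|\partial_tX\|_6\le CD^{1/2},\qquad \|X\|_{W^{1,q}}\le C_q\|z\|_q,\qquad \|X\|_\infty+\|\operatorname{div}X\|_\infty\le C .
$$

The bound on $V$ follows. So does that on $I$, since $|I|\le\|\sqrt\rho\,u\|_2\|\sqrt\rho\|_3\|X\|_6$.

We may use $X$ as a test function in (W3). To see this, mollify $z$ in time. Then approximate the result and its time derivative, boundedly and almost everywhere, by functions of mean zero in $C_c^\infty(\Omega)$. The corresponding test functions are Lipschitz and compactly supported in space. Their divergences converge boundedly and almost everywhere, so the pressure term converges by dominated convergence. The remaining terms converge because $\rho u\in L^2(L^{6/5})$, $\rho u\otimes u\in L^1(L^{15/14})$ and $\mathbb S\in L^2(L^{4/3})$ locally in time, and $\rho\nabla\Phi\in L^\infty(L^1)$. We obtain

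$$
I(t_2)-I(t_1)-\int_{t_1}^{t_2}V\,dt=\int_{t_1}^{t_2}\!\!\int\big(\rho u\cdot\partial_tX+\rho u\otimes u:\nabla X-\mathbb S:\nabla X\big)\,dt .
$$

The first two spatial integrals are bounded by $\|\rho\|_{3/2}\|u\|_6\|\partial_tX\|_6\le CD$ and $\|\rho\|_{5/3}\|u\|_6^2\|\nabla X\|_{15}\le CD$. Since $|\mathbb S|\le C(1+|\vartheta-T|)|\nabla u|$, the third is at most

$$
C\|\nabla u\|_2\big(\|\nabla X\|_2+\|\vartheta-T\|_6\|\nabla X\|_3\big)\le C\big(D^{1/2}\|z\|_2+D\big).\qquad ∎
$$

## 4. The equilibria

The next result identifies the limits of solutions that produce little entropy. The monotonicity argument is of the type used in [9, 10].

**Proposition 4.1.** *Let $(\rho_n,u_n,\vartheta_n)\in\mathcal C$, and suppose that the essential oscillation of $S_n$ on $(0,1)$ tends to zero. Then there is an equilibrium $(r,\Theta)$, of mass $M$ and energy $E_0$, such that, along a subsequence and for almost all $t\in(0,1)$,*

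$$
\rho_n(t)\to r\ \text{ in } L^{5/3},\qquad \vartheta_n(t)\to\Theta\ \text{ in } L^6,\qquad S_n(t)\to\int\eta(r,\Theta).
$$

*Proof.* We pass to subsequences without comment. By Lemma 3.1, $\int_0^1D_n\,dt\to0$. We may assume that $D_n(t)\to0$ and $S_n(t)\to S_*$ for almost all $t$, where $S_*$ is a constant.

*The temperature.* We may also assume that $\rho_n(0)$ generates a Young measure $(\nu_x)$. By (3.5), $b(\rho_n(t))-b(\rho_n(0))\to0$ in $(W^{1,6/5})^*$, uniformly in $t\in[0,1]$, for every bounded $b$ in (W2). Approximation and the $L^{5/3}$ bound then show that

$$
\beta(\rho_n(t))\rightharpoonup\int\beta\,d\nu_x\quad\text{in }L^1(\Omega) \tag{4.1}
$$

for every $t\in[0,1]$ and every continuous $\beta$ with $\beta(\lambda)=o(\lambda^{5/3})$ at infinity. In particular, $\rho_n(t)$ converges weakly in $L^{5/3}$ to a function $r$ of mass $M$ that does not depend on $t$.

The function $\Sigma(v):=\iint\eta(\lambda,v)\,d\nu_x(\lambda)\,dx$ is strictly increasing. The functions $v\mapsto\int\eta(\rho_n(t),v)$ converge to it, and are uniformly Lipschitz on compact subsets of $(0,\infty)$. By Lemma 3.1, for almost all $t$, every limit point of $T_n(t)$ is positive and solves $\Sigma(v)=S_*$. So $T_n(t)$ converges to a constant $\Theta>0$, and $\vartheta_n(t)\to\Theta$ in $L^6$ by (3.2).

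Put $q_n:=p(\rho_n,\Theta)$. Lemma 3.1(iii) and dominated convergence in time give $p(\rho_n,\vartheta_n)-q_n\to0$ in $L^1((0,1)\times\Omega)$.

*The density.* Compactness of $K$ gives $\rho_n(t)\nabla\Phi_n(t)\rightharpoonup r\nabla\Phi_*$ in $L^{15/14}$, where $\Phi_*:=F+Kr$. The functions $\int_0^1q_n\,dt$ converge, against $C_c(\Omega)$, to a finite measure $q\ge p(0,\Theta)$. In (W3), tested against a fixed field in $C_c^\infty(\Omega)$, all terms involving $u_n$ tend to zero. Therefore

$$
\nabla q=r\nabla\Phi_* . \tag{4.2}
$$

The right-hand side belongs to $L^{15/13}$, and so $q$ is a function in $W^{1,15/13}(\Omega)$.

Apply Lemma 3.2 with $\omega=1$. Since $I_n(t)\to0$ for almost all $t$ and $V_n$ is bounded, $\int_0^1V_n\,dt\to0$. By (4.1), $z_n(t)$ has a weak* limit $\bar z$ independent of $t$, and so $\mathcal Bz_n(t)\to\mathcal B\bar z$ uniformly on $\Omega$. The force term in $V_n(t)$ therefore converges to $\int\nabla q\cdot\mathcal B\bar z=-\int q\bar z$. It follows that

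$$
\int_0^1\!\!\int(q_n-q)z_n\,dt\to0 . \tag{4.3}
$$

Take $b=0$ and $\zeta\in C_c(\Omega)$ with non-zero mean. Then (4.3) and the definition of $q$ give

$$
\int_0^1\!\!\int(q_n-q)\,dt\to0. \tag{4.4}
$$

The means $\langle b(\rho_n(t))-\zeta\rangle$ converge uniformly in $t$ to a constant. By (4.4), they can be omitted from $z_n$ in (4.3).

Now define $\tilde r\ge0$ by $p(\tilde r,\Theta)=q$, and take $b(\lambda)=\lambda/(1+\lambda)$ and $\zeta=b(\tilde r)$. We obtain

$$
\int_0^1\!\!\int\big(p(\rho_n,\Theta)-p(\tilde r,\Theta)\big)\big(b(\rho_n)-b(\tilde r)\big)\,dt\to0 .
$$

Both $p(\cdot,\Theta)$ and $b$ are strictly increasing, so $\rho_n\to\tilde r$ almost everywhere. By (4.4) and Scheffé's lemma, $q_n\to q$ in $L^1$. Since $\rho_n^{5/3}\le Cq_n$, we have $\rho_n\to\tilde r$ in $L^{5/3}((0,1)\times\Omega)$, and $\tilde r=r$. The stated convergences follow. The energy and entropy pass to the limit by Lemma 3.1.

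*The limit.* Sobolev's inequality gives $q\in L^{15/8}$, and so $r\in L^{25/8}$. As $25/8>3$, $\nabla\Phi_*$ is bounded. By (4.2), $q\in W^{1,25/8}\subset L^\infty$. Hence $r$ is bounded and $q$ is Lipschitz.

By (2.2), $q_0:=q-p(0,\Theta)\asymp r$, so that $|\nabla q_0|\le Cq_0$. The functions $\log(q_0+\delta)$ are thus Lipschitz, uniformly in $\delta>0$. Since $q_0\not\equiv0$ and $\Omega$ is connected, $\inf q_0>0$. So $\inf r>0$ and $r\in W^{1,\infty}$. Finally, (2.1) and (4.2) give $\nabla g(r,\Theta)=\nabla\Phi_*$. ∎

## 5. A finite-dimensional manifold of states

Fix an equilibrium $(r_*,\Theta_*)$ of mass $M$ and energy $E_0$. Constants may now depend on it. Let $\mathcal U$ be the set of pairs $(r,\Theta)$ for which $\int r=M$ and

$$
\|r-r_*\|_\infty+\|\nabla(r-r_*)\|_\infty+|\Theta-\Theta_*|<\tfrac12\min(\inf r_*,\Theta_*).
$$

Put $\lambda_0:=2\sup r_*+1$. Fix an increasing concave $C^1$ function $b$ that equals $\lambda$ on $[0,\lambda_0]$ and is constant for large $\lambda$.

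For $(r,\Theta)\in\mathcal U$ and $\rho\ge0$, write

$$
w:=\rho-r,\qquad j(w):=\min(w^2,|w|^{5/3}),\qquad W:=\int j(w).
$$

Let $v$ range over a compact interval in $(0,\infty)$ containing the temperatures in $\mathcal U$ and the values of $T$ in Lemma 3.1(iii). There is a $c_1>0$ such that, pointwise,

$$
\begin{gathered}
c_1j(w)\le f(\rho,v)-f(r,v)-g(r,v)w\le Cj(w),\\
c_1j(w)\le\big(p(\rho,v)-p(r,v)\big)\big(b(\rho)-r\big)/r,\\
|p(\rho,v)-p(r,v)-p_\rho(r,v)w|+|b(\rho)-r|^2+|\rho-b(\rho)|\le Cj(w),\\
|\eta(\rho,v)-\eta(r,\Theta)-\eta_\rho(r,\Theta)w-\eta_\vartheta(r,\Theta)(v-\Theta)|\le C\big(j(w)+(v-\Theta)^2\big).
\end{gathered}\tag{5.1}
$$

For $r/2\le\rho\le\lambda_0$, these follow from Taylor's formula and $p_\rho=\rho f_{\rho\rho}\ge c$. For other $\rho$ we have $j(w)\asymp1+\rho^{5/3}$, and they follow from (2.1) and (2.2).

If $\rho$ belongs to a solution in $\mathcal C$, then $W$ is bounded. Splitting $\Omega$ according to whether $|w|\le1$ gives

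$$
\|w\|_{5/3}^2\le C(W+W^{6/5})\le C_1W. \tag{5.2}
$$

Let $\mathcal V_N$ be the space of polynomials of degree at most $N$ with mean zero. The orthogonal projection $\Pi_N$ onto $\mathcal V_N$ extends to $L^1(\Omega)$.

**Lemma 5.1.** *For each $\delta>0$ there are $N$ and $\kappa>0$ such that*

$$
(Kw,w)\le\delta\|w\|_{5/3}^2+\kappa\|\Pi_Nw\|_2^2\qquad\text{for all } w\in L^{5/3}\text{ with }\langle w\rangle=0 .
$$

*Proof.* Otherwise there are $w_N$ of mean zero and unit norm with $(Kw_N,w_N)>\delta+N\|\Pi_Nw_N\|_2^2$. All moments of $w_N$ then tend to zero, so $w_N\rightharpoonup0$ in $L^{5/3}$. Since $K$ is compact, $(Kw_N,w_N)\to0$, which is a contradiction. ∎

We choose $\delta$ so small that $\delta C_1\le c_1/2$, and that $\delta\|w\|_{5/3}^2\le\frac12\int g_\rho(r_*,\Theta_*)w^2$ for all $w\in L^2$. We then fix $\kappa$, $\mathcal V=\mathcal V_N$ and $\Pi=\Pi_N$ as in the lemma. If $G\le0$, we take $\mathcal V=\{0\}$, $\Pi=0$ and $\kappa=1$.

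The chemical potential is itself a balanced coordinate for the density: it behaves like $\vartheta\log\rho$ near vacuum, and like $\rho^{2/3}$ at high density. Gravitation can destroy its monotonicity. Adding $\kappa\Pi r$ restores this, and we obtain the centred chart

$$
\phi(r,\Theta):=g(r,\Theta)-Kr-F+\kappa\Pi r-\big\langle g(r,\Theta)-Kr-F\big\rangle .
$$

Our manifold lies in $\phi^{-1}(\mathcal V)$; compare Example 6.1 of [15].

**Proposition 5.1.** *There is a ball $B\subset\mathcal V$, centred at $y_*:=\Pi r_*$, and an analytic map $B\ni y\mapsto(r_y,\Theta_y)\in\mathcal U$ with bounded derivative, taking $y_*$ to $(r_*,\Theta_*)$, such that*

$$
\phi(r_y,\Theta_y)=\kappa y,\qquad E(r_y,\Theta_y)+\tfrac\kappa2\|\Pi r_y-y\|_2^2=E_0 . \tag{5.3}
$$

*The function $s(y):=\int\eta(r_y,\Theta_y)$ is analytic, and*

$$
\nabla s(y)=\kappa(\Pi r_y-y)/\Theta_y . \tag{5.4}
$$

*Proof.* There is nothing to prove if $G\le0$. Otherwise, let $\mathcal X$ be the space of functions of mean zero in $W^{1,\infty}$. Since $W^{1,\infty}$ is a Banach algebra, (C3) shows that the left-hand sides of (5.3) are analytic functions of $(r-r_*,\Theta,y)$, with values in $\mathcal X\times\mathbb R$.

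By (2.1) and $e_\rho=g+\vartheta\eta_\rho$, their derivative in the first two variables at the equilibrium is

$$
(w,\theta)\mapsto\Big(h-\langle h\rangle,\ \Theta_*\int(\eta_\rho w+\eta_\vartheta\theta)\Big),\qquad h:=g_\rho w-\eta_\rho\theta-Kw+\kappa\Pi w .
$$

The map $w\mapsto g_\rho w-\langle g_\rho w\rangle$ is invertible on $\mathcal X$, and the other terms are compact. So the derivative is Fredholm of index zero. If $(w,\theta)$ is in its kernel, then

$$
0=(h,w)=\int g_\rho w^2-(Kw,w)+\kappa\|\Pi w\|_2^2+\theta^2\int\eta_\vartheta .
$$

By the choice of $\delta$, this forces $w=0$ and $\theta=0$. The analytic implicit function theorem now gives the map.

Differentiate the second equation in (5.3) in a direction $y'\in\mathcal V$, denoting derivatives by primes. This gives

$$
\big(g-Kr_y-F+\kappa(\Pi r_y-y),\,r_y'\big)+\Theta_ys'-\kappa(\Pi r_y-y,y')=0 .
$$

The first pairing vanishes, because its first entry is constant and $r_y'$ has mean zero. This proves (5.4). ∎

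For $y\in B$, write $(r,\Theta)=(r_y,\Theta_y)$. For a solution in $\mathcal C$, at any time, put

$$
w:=\rho-r,\qquad \theta:=T-\Theta,\qquad d:=\Pi\rho-y,
$$

and define the *relative energy*

$$
R:=\Theta\big(s(y)-S\big)+\tfrac\kappa2\|d\|_2^2 . \tag{5.5}
$$

**Lemma 5.2.** *We have*

$$
R\ge c\big(\|\sqrt\rho\,u\|_2^2+W+\|\vartheta-\Theta\|_2^2+\|\vartheta-\Theta\|_4^4\big). \tag{5.6}
$$

*If $D\le\delta_0$, then also $R\le C(D+W+\theta^2)$.*

*Proof.* Since $y-\Pi r=\Pi w-d$, the first equation in (5.3) reads

$$
F+Kr=g(r,\Theta)-\kappa(\Pi w-d)+\text{constant}. \tag{5.7}
$$

Subtract the second equation in (5.3) from (W4), and use (5.7) and $\int w=0$. The result is

$$
R=\tfrac12\int\rho|u|^2+\int H+\int\big(f(\rho,\Theta)-f(r,\Theta)-g(r,\Theta)w\big)-\tfrac12(Kw,w)+\tfrac\kappa2\|\Pi w\|_2^2,
$$

where, by (2.1),

$$
H:=(e-\Theta\eta)(\rho,\vartheta)-f(\rho,\Theta)=\int_\Theta^\vartheta e_\vartheta(\rho,v)\Big(1-\frac\Theta v\Big)dv .
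$$

By (5.1), (5.2) and Lemma 5.1, the last three terms of $R$ have a sum between $c_1W/2$ and $CW$.

Put $m:=(\vartheta-\Theta)^2+(\vartheta-\Theta)^4$. We have $\int_\Theta^\vartheta v^2(v-\Theta)\,dv\asymp m$, and $x-1-\log x\le(x-1)\log x$ for $x>0$. So (2.2) gives

$$
cm\le H\le Cm+C\rho(\vartheta-\Theta)(\log\vartheta-\log\Theta).
$$

The lower bound proves (5.6).

By (3.1), the product $(\vartheta-\Theta)(\log\vartheta-\log\Theta)$ is at most $(\chi(\vartheta)-\chi(\Theta))^2$. Since $\|\rho\|_{3/2}$ and $\|\vartheta\|_4$ are bounded,

$$
\int H\le C\|\chi(\vartheta)-\chi(\Theta)\|_6^2\le CD+C\big(\chi(T)-\chi(\Theta)\big)^2 .
$$

If $D\le\delta_0$, then $T$ lies in a fixed compact subset of $(0,\infty)$, and the last term is at most $C\theta^2$. The kinetic energy is at most $CD$ by Lemma 3.1. ∎

## 6. Convergence

We keep the notation of Section 5. In (3.3), we use the function $b$ fixed there, with $\zeta=r$ and $\omega=1/r$. The constants in Lemma 3.2 are then uniform in $y\in B$. By (5.1) and $\langle w\rangle=0$,

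$$
|\langle b(\rho)-r\rangle|+\|z-w\|_1+\|z\|_2^2\le CW,\qquad \|\mathcal Bz\|_\infty\le C\|z\|_4\le CW^{1/4}. \tag{6.1}
$$

Put $\tilde D:=D+\|d\|_2^2$.

**Lemma 6.1.** *There is an $\varepsilon>0$ such that $V\ge cR-C\tilde D$ whenever $R\le\varepsilon$.*

*Proof.* We take $\varepsilon\le\delta_0$, and decrease it once more at the end. If $\tilde D\ge\varepsilon$, the claim follows from $|V|\le C$, with a constant depending on $\varepsilon$. So suppose that $\tilde D<\varepsilon$, and put

$$
\Lambda:=W+\theta^2+\tilde D .
$$

By (3.2) and Lemma 5.2,

$$
cR\le\Lambda\le C(R+\tilde D)\le C\varepsilon. \tag{6.2}
$$

Let $V_T$ be $V$ with $p(\rho,T)$ in place of $p(\rho,\vartheta)$. The difference between these pressures is at most $C(1+|w|+|\vartheta-T|^3)|\vartheta-T|$. Also, $\|\operatorname{div}X\|_2\le CW^{1/2}$ and $\|\operatorname{div}X\|_\infty\le C$. So (3.2) and (5.2) give

$$
|V-V_T|\le C(DW)^{1/2}+CD\le C(\tilde D\Lambda)^{1/2}. \tag{6.3}
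$$

Now put

$$
\hat p:=p(\rho,T)-p(r,T),\qquad h:=g(r,T)-g(r,\Theta)-Kw+\kappa(\Pi w-d),\qquad Y:=\mathcal Bz .
$$

The mapping properties of $K$ show that $\|h\|_\infty+\|\nabla h\|_{5/2}\le C\Lambda^{1/2}$. By (5.7), $\nabla\Phi=\nabla g(r,T)-\nabla h$, and by (2.1),

$$
\nabla p(r,T)=r\nabla g(r,T)=p_\rho(r,T)\nabla r .
$$

Substituting $X=Y/r$ and integrating by parts, we find that

$$
V_T=\int\frac{\hat p\,z}{r}+\int hz-\int\big(\hat p-p_\rho(r,T)w\big)\frac{\nabla r\cdot Y}{r^2}-\int\frac wr\,\nabla h\cdot Y . \tag{6.4}
$$

We estimate these terms with (5.1), (5.2) and (6.1). The last two are $O(\Lambda^{5/4})$. Since $\|\hat p\|_1\le CW^{1/2}$, the first is at least $c_1W-C\Lambda^{3/2}$. The second is $(h,w)+O(\Lambda^{3/2})$. By $g_\vartheta=-\eta_\rho$ and Lemma 5.1,

$$
(h,w)\ge-\theta\int\eta_\rho(r,\Theta)w-\frac{c_1}2W-C(\tilde D\Lambda)^{1/2}-C\Lambda^{3/2}. \tag{6.5}
$$

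The first term in (6.5) has a favourable sign, up to small errors. Indeed, (5.5) and (6.2) give $S-s(y)=O(\Lambda)$. On the other hand, Lemma 3.1(iii) and the last line of (5.1) give

$$
S-s(y)=\int\eta_\rho(r,\Theta)w+\theta\int\eta_\vartheta(r,\Theta)+O(D^{1/2}+\Lambda).
$$

Multiplying by $\theta$ and using $\eta_\vartheta\ge c$, we obtain

$$
-\theta\int\eta_\rho(r,\Theta)w\ge c\theta^2-C(\tilde D\Lambda)^{1/2}-C\Lambda^{3/2}.
$$

Together with (6.3)–(6.5), this shows that

$$
V\ge c(W+\theta^2)-C(\tilde D\Lambda)^{1/2}-C\Lambda^{5/4},
$$

with constants independent of $\varepsilon$. Young's inequality and (6.2) now give $V\ge c\Lambda-C\tilde D\ge cR-C\tilde D$, provided that $\varepsilon$ is small enough. ∎

Let $y(t):=\Pi\rho(t)$. Testing the continuity equation against polynomials, and using Lemma 3.1(ii), we have

$$
\|y(t')-y(t)\|_2\le C\int_t^{t'}D^{1/2}\,dt''\le C(t'-t)^{1/2}\big(S(t')-S(t)\big)^{1/2}. \tag{6.6}
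$$

**Proposition 6.1.** *There are an integer $L\ge1$ and constants $\delta_1,C>0$ with the following property. For a solution in $\mathcal C$ and a time $t\in\mathcal T$, put $J:=S(t+L)-S(t)$. If*

$$
y(t)\in B,\qquad s(y(t))-S(t)\le\delta_1,\qquad J\le\delta_1,
$$

*then*

$$
0\le s(y(t))-S(t)\le CJ .
$$

*Proof.* Keep $y=y(t)$ fixed throughout $[t,t+L]$, so that $r$ and $\Theta$ do not vary and $d(t)=0$. The lower bound is then (5.6). In what follows, $c$ and $C$ do not depend on $L$.

By (6.6), $\|d\|_2^2\le CLJ$ on this interval. So (5.5) and Lemma 3.1(ii) give

$$
|R(t')-R(t)|\le CLJ\quad\text{for } t'\in[t,t+L],\qquad \int_t^{t+L}\tilde D\,dt'\le CL^2J . \tag{6.7}
$$

If $L\delta_1$ is small enough, then $R\le\varepsilon$ on the interval, and Lemma 6.1 applies.

By (5.6) and (6.1), $\|z\|_2^2\le CR$ and $|I|\le CR$. Lemmas 3.2 and 6.1 therefore give

$$
c\int_t^{t+L}R\,dt'\le C\big(R(t)+R(t+L)\big)+C\int_t^{t+L}\big(\tilde D+(DR)^{1/2}\big)\,dt' .
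$$

We absorb $(DR)^{1/2}$ by Young's inequality and use (6.7). This leaves

$$
cLR(t)\le CR(t)+CL^2J .
$$

Fix $L$ with $cL\ge2C$, and then fix $\delta_1$ as above. ∎

**Theorem 6.1.** *Assume* (C1)–(C3).

(i) *For every weak solution in $\mathcal C$, there are an equilibrium $(r_*,\Theta_*)$ of mass $M$ and energy $E_0$, and constants $C,\gamma>0$, such that* (1.3) *holds for almost all $t>0$.*

(ii) *If $G\le0$, the equilibrium is the same for all solutions in $\mathcal C$, and the right-hand side of* (1.3) *can be replaced by $Ce^{-\gamma t}$. The constants then depend only on $\Omega$, $F$, $G$, the constitutive functions and $(M,E_0,S_0)$.*

*Proof.* The entropy of a given solution increases to a finite limit $S_*$. Put $A(t):=S_*-S(t)$. Apply Proposition 4.1 to the integer time shifts of the solution. This gives an equilibrium $(r_*,\Theta_*)$ with entropy $S_*$, and times $t_n\to\infty$ in $\mathcal T$ at which $\rho(t_n)\to r_*$ in $L^{5/3}$. We use this equilibrium in Section 5. Thus $s(y_*)=S_*$ and $y(t_n)\to y_*$.

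Suppose first that $G>0$. Łojasiewicz's inequality [14], for the analytic function $s$, states that

$$
|s(y)-S_*|^{1-\alpha}\le C\|\nabla s(y)\|_2 \tag{6.8}
$$

near $y_*$, for some $\alpha\in(0,\frac12)$. Shrink $B$ so that (6.8) holds on it, together with $|s-S_*|\le\delta_1/2$.

Consider a time $t\in\mathcal T$ with $A(t)\le\delta_1/2$ and $y(t)\in B$. Take $y=y(t)$ in (5.5), and put $J=A(t)-A(t+L)$. Proposition 6.1 gives $R(t)\le CJ$. By (5.4), (5.2) and (5.6),

$$
\|\nabla s(y)\|_2\le C\|\Pi w\|_2\le CR(t)^{1/2}.
$$

Since $A(t)=R(t)/\Theta_y-(s(y)-S_*)$, it follows from (6.8) that

$$
A(t)^{2-2\alpha}\le C\big(A(t)-A(t+L)\big). \tag{6.9}
$$

If $A(t)>0$, then (6.9) and concavity of $x^\alpha$ give

$$
J^{1/2}\le CJA(t)^{\alpha-1}\le C\big(A(t)^\alpha-A(t+L)^\alpha\big).
$$

The outer inequality is trivial if $A(t)=0$. So, by (6.6) and continuity of $y$,

$$
\sup_{t\le t'\le t+L}\|y(t')-y(t)\|_2\le C\big(A(t)^\alpha-A(t+L)^\alpha\big). \tag{6.10}
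$$

Apply this successively at $t_n,\ t_n+L,\ t_n+2L,\dots$. The right-hand sides sum to at most $CA(t_n)^\alpha$. For large $n$, induction therefore shows that $y$ never leaves $B$ after $t_n$, and that

$$
\sup_{t'\ge t_n}\|y(t')-y(t_n)\|_2\le CA(t_n)^\alpha .
$$

Letting $n\to\infty$ proves that $y(t)\to y_*$.

Consequently, (6.9) and (6.10) hold for all large $t\in\mathcal T$. Summing (6.10) gives $\|y(t)-y_*\|_2\le CA(t)^\alpha$. As long as $A(t+L)>0$, (6.9) and convexity of $x^{2\alpha-1}$ give

$$
A(t+L)^{2\alpha-1}-A(t)^{2\alpha-1}\ge c .
$$

Hence $A(t)\le Ct^{-1/(1-2\alpha)}$ for large $t$.

Finally, $R(t)\le CA(t)$, and $y\mapsto(r_y,\Theta_y)$ is Lipschitz. By (5.2) and (5.6), the left-hand side of (1.3) is at most $C(A^{1/4}+A^\alpha)$ for large $t$. It is bounded for all $t$ by Lemma 3.1. This proves (i) for $G>0$.

Now suppose that $G\le0$. Then $\mathcal V=\{0\}$ and $s=S_*$. For *every* solution in $\mathcal C$, (5.5) reads $R=\Theta_*(S_*-S)$. Any equilibrium produced by Proposition 4.1 is a stationary member of $\mathcal C$, so its entropy is at most $S_*$ by (5.6). Exchanging the two equilibria shows that their entropies are equal. By (5.6) again, they coincide.

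It follows that there is a $\delta_2>0$ with the following property: if the entropy of a solution in $\mathcal C$ oscillates by at most $\delta_2$ on $(n,n+1)$, then $S_*-S(t)\le\delta_1$ for $t\ge n+1$. Otherwise, a sequence of shifted solutions would contradict Proposition 4.1. The total increase of $S$ is at most $C$, so such an interval occurs with $n\le C/\delta_2$.

After that time, Proposition 6.1 gives

$$
S_*-S(t+L)\le(1-c)\big(S_*-S(t)\big).
$$

So $R$ decays exponentially, uniformly over $\mathcal C$. Part (ii), and with it the remaining case of (i), follows from (5.2) and (5.6). ∎

**Remark 6.1.** If $G>0$ and the Hessian of $s$ at $y_*$ is non-singular, then (6.8) holds with $\alpha=\frac12$. In that case (6.9) gives exponential convergence. The Hessian need not be definite.

The two examples below show that the hypotheses cover a familiar gas, and that the difficulty with continua of equilibria does occur.

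**Example 6.1.** Let $P(Z)=Z+Z^{5/3}$ and $Q(Z)=-\log Z$. Conditions (C1) and (C3) hold, and

$$
p=\rho\vartheta+\rho^{5/3}+\tfrac a3\vartheta^4,\qquad g=\vartheta\log\rho+\tfrac52\rho^{2/3}+\tfrac52\vartheta-\tfrac32\vartheta\log\vartheta .
$$

The pressure is the sum of thermal, degeneracy and radiation terms. The dependence of $g$ on $\rho$ is the sum of a logarithm and a power, as in a balanced chart.

**Example 6.2.** Let $\Omega$ be a solid torus of revolution, let $F=0$, and fix $M$. Averaged over rotations, the kernel $|x-x'|^{-1}$ has only a logarithmic singularity on $\Omega$. For axisymmetric $\rho$ of mass $M$, this gives

$$
(K\rho,\rho)\le CG\|\rho\|_{15/13}\le CG\|\rho\|_{5/3}^{1/3}.
$$

By (2.2), every axisymmetric state has energy at least $-CG^{5/4}$.

On the other hand, consider a gas at rest with $\vartheta=1$, spread uniformly over a ball of radius $\ell/G$. Its energy is at most $C+CG^2/\ell^2-cG^2/\ell$. For a fixed large $\ell$ and all large $G$, this is below $-CG^{5/4}$. A solution with this energy converges, by Theorem 6.1, to an equilibrium that is not axisymmetric. The rotations of that equilibrium form a continuum with the same mass, energy and entropy, and the solution selects exactly one of them.

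## 7. Concluding remarks

The proof does not show that a weak solution becomes regular, or even that its density becomes positive. Only the comparison states need these properties. The solution enters through its energy and entropy, the finitely many moments $\Pi\rho$, and one bounded function of its density. This is why convergence can be proved while regularity and uniqueness remain unknown.

The logarithmic behaviour of the chemical potential at low density is essential to the method. It follows from $P'(0)>0$, and it makes every equilibrium strictly positive. For a purely polytropic barotropic gas, equilibria can have vacuum regions and free boundaries, and we make no claim about that case. We have also not treated slip boundary conditions, under which an axisymmetric container conserves angular momentum.

Analyticity is used only in Proposition 5.1 and (6.8), and we do not know whether it can be removed when $G>0$. In that case the constants in (1.3) depend on the solution, since the proof gives no bound on the time spent near other equilibria before the final approach.
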